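\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\adw}{adw}
\DeclareMathOperator{\entw}{entw}
\DeclareMathOperator{\subw}{subw}
\DeclareMathOperator{\width}{width}

\title{The size of convex formulations of valued CSPs\\ seen from the other side}
\author{Claude}
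\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A valued constraint satisfaction problem (VCSP) whose left-hand side structure has a core of treewidth $t$ can be solved over a domain of size $n$ by a linear program of size $O(n^{t+1})$. Carbonnel, Romero, and \v{Z}ivn\'y [FOCS'18] determined when smaller programs from the Sherali-Adams hierarchy suffice. They also showed that, for bounded arity, unbounded $t$ rules out polynomial time unless FPT $=$ W[1].

We prove, unconditionally, that no linear or semidefinite program does better. For every finite-valued left-hand side structure, every semidefinite formulation needs matrices of order $\Omega((n/\log n)^{t+1})$. More generally, for every graphical model and all domain sizes, the junction tree program is optimal among semidefinite programs up to a polylogarithmic factor, even for constant-factor approximation. For sparse right-hand sides, we show that the exponent of the smallest linear program is exactly the entropic width of the core. These results classify all classes of finite-valued structures, of any arity, that have small convex formulations.
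\end{abstract}

\section{Introduction}

\subsection{Valued Constraint Satisfaction Problems}

An instance of the valued constraint satisfaction problem (VCSP) is a pair of valued structures. The left-hand side lists the variables and the weighted scopes of the constraints. The right-hand side, or \emph{target}, supplies the domain and the cost functions. The task is to find the least cost of a mapping from the first to the second.

Restrictions on the left-hand side are governed by treewidth. For decision problems of bounded arity, the tractable classes are those whose cores have bounded treewidth, assuming FPT $\neq$ W[1]~\cite{DKV,Grohe}. Carbonnel, Romero, and \v{Z}ivn\'y~\cite{CRZ} introduced cores of valued structures and proved the corresponding theorem for VCSPs. They also found the exact level of the Sherali-Adams hierarchy that solves all instances with a given left-hand side. For unbounded arity, the relevant parameter is Marx's submodular width~\cite{Marx13}.

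\subsection{Convex Formulations}

If the core has treewidth $t$ and the domain has $n$ elements, dynamic programming gives a linear program of size $O(n^{t+1})$, the \emph{junction tree program}~\cite{WJ,KK}. The results above leave open whether $t+1$ is the right exponent. Their hardness parts are conditional and do not determine the exponent, and their unconditional part concerns one hierarchy.

A different linear program might be smaller, and a semidefinite program might be much smaller. A matrix of order $n^{d}$ can store marginals of $2d$ variables, so one might expect semidefinite programming to halve the exponent. On the Boolean domain such a saving does occur: the sum-of-squares hierarchy optimises every quadratic function of $k$ variables at level $\lceil k/2\rceil$~\cite{FSP}. We show that on large domains no structure admits any saving in the exponent.

\subsection{Contributions}

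Formulations may be non-uniform and have arbitrary real coefficients. The size of a semidefinite program is the order of its matrix. No result uses a complexity-theoretic assumption.

\paragraph{(1) The exact exponent}
For every finite-valued structure whose core has treewidth $t$, the smallest linear and semidefinite formulations both have size $n^{t+1}$, up to a factor $O(\log^{t+1}n)$ (Theorem~\ref{thm:main}). This follows from a bound for the marginal polytope of an arbitrary hypergraph with arbitrary domain sizes (Theorem~\ref{thm:junction}). That bound also holds for relaxations that approximate the optimum within any fixed factor.

\paragraph{(2) Power of sum-of-squares}
The main technical step is a sum-of-squares lower bound with no loss in the degree (Theorem~\ref{thm:sos}). On a hypergraph of treewidth $t$ with edges of size at most $t$, the relaxation whose moment matrix is indexed by all assignments to $t$ variables has an unbounded integrality gap. Its entries involve up to $2t$ variables, often all of them, so the usual parity pseudo-expectations do not apply.

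\paragraph{(3) Sparse targets}
Measured by the number $N$ of finite-cost tuples of the target, the smallest linear formulation has worst-case size $N^{w\pm o(1)}$, where $w$ is the entropic width of the core (Theorem~\ref{thm:sparse}).

\paragraph{(4) Classification}
A class of finite-valued structures, of any arity, has linear or semidefinite formulations of size $f(\A)N^{O(1)}$ if and only if its cores have bounded submodular width (Theorem~\ref{thm:class}).

\subsection{Related work}

Lower bounds for general formulations start with Yannakakis~\cite{Yann}. Chan, Lee, Raghavendra, and Steurer~\cite{CLRS} lifted Sherali-Adams lower bounds to all linear programs; see also~\cite{KMR}. Lee, Raghavendra, and Steurer~\cite{LRS} lifted sum-of-squares lower bounds to all semidefinite programs. Thapper and \v{Z}ivn\'y~\cite{TZ} applied the latter to fixed constraint languages. With parity instances, these methods lead to bounds of the form $n^{\Omega(t)}$. For semidefinite programs, both the parity instances and the lifting lose a constant factor in the exponent. Our Lemmas~\ref{lem:sdplift} and~\ref{lem:lplift} follow the arguments of~\cite{LRS} and~\cite{CLRS}, arranged to be lossless for a base instance of constant size. To our knowledge the construction in Section~\ref{sec:sos} is new. It starts from the parity instances on brambles used in~\cite{ABD,CRZ}, and it ends with an approximate Efron-Stein decomposition like those used on high-dimensional expanders~\cite{GLL}.

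Exact exponents were known in other restricted models. They are $t+1$ for monotone arithmetic circuits computing homomorphism polynomials~\cite{KPR}, and the entropic width for semiring circuits on sparse inputs~\cite{FKZ}. Entropic width appears in~\cite{ANS}, and it is compared with other widths in~\cite{LMS}. For general algorithms, Marx's lower bound~\cite{Marx10} loses a logarithmic factor in the exponent and is conditional. Boolean domains with growing graphs are studied in~\cite{AFHMS,GJW}. We say nothing new about that regime, since our constants depend on the structure.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $\log$ is to base $2$.

\paragraph{Hypergraphs}
A hypergraph $H=(V,E)$ has non-empty edges and no isolated vertices, and $k=|V|$. Connectivity, tree decompositions and treewidth refer to its Gaifman graph. Every edge lies in a bag, and we may assume that there are at most $k$ bags. A \emph{bramble} is a family of non-empty connected vertex sets such that the union of any two is connected. A set \emph{covers} a bramble if it meets every member.

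\begin{theorem}[\cite{ST}]\label{thm:st}
A graph of treewidth $t$ has a bramble with no cover of size at most $t$.
\end{theorem}

\paragraph{Systems and marginal polytopes}
A \emph{system} $I$ on $H$ has a finite non-empty domain $\Gamma_v$ for each vertex and a relation $R_e\subseteq\prod_{v\in e}\Gamma_v$ for each edge. For an assignment $x$, let $x_S$ be its restriction to $S$, and let $\viol(x)$ be the number of edges with $x_e\notin R_e$. A \emph{solution} has $\viol(x)=0$.

The \emph{marginal polytope} $P(I)$ has a coordinate for every $e\in E$ and $b\in R_e$. It is the convex hull of the vectors $(\mathbf 1[x_e=b])_{e,b}$ over all solutions $x$. We write $P(H,\mathbf n)$ when the domains are $[n_v]$ and all relations are full.

Fix a tree decomposition and, for each bag, a table of assignments satisfying the edges inside the bag. The \emph{junction tree program} asks for a probability distribution on each table, with adjacent bags agreeing on their intersection. It projects onto the convex hull of the solutions whose restrictions lie in the tables~\cite{WJ}.

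\paragraph{Juntas and local families}
An \emph{$S$-junta} is a real function of assignments that depends only on $x_S$. Let $\cS$ be a down-closed family of subsets of $V$. An \emph{$\cS$-sum} is a sum of $S$-juntas with $S\in\cS$. Fix an assignment $o$, and for any function $g$ put
\begin{equation}\label{eq:anchor}
g_S(x)=\sum_{J\subseteq S}(-1)^{|S\setminus J|}\,g(x_J,o_{V\setminus J}).
\end{equation}
Then $g_S$ is an $S$-junta and $g=\sum_{S\subseteq V}g_S$. If $g$ is a $T$-junta, then $g_S=0$ unless $S\subseteq T$. In particular, $g=\sum_{S\in\cS}g_S$ for every $\cS$-sum $g$.

A \emph{local family} on $\cS$ consists of distributions $\nu_S$ on assignments to $S$, for $S\in\cS$, such that $\nu_T$ is the marginal of $\nu_S$ whenever $T\subseteq S$. It is \emph{global} if it consists of the marginals of one distribution on full assignments. When $E\subseteq\cS$, it is \emph{satisfying} if each $\nu_e$ is supported on $R_e$.

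\paragraph{Size}
For a convex set $K$, let $\sdp(K)$ be the least $r\ge1$ such that $K$ is an affine image of an affine section of the cone of $r\times r$ positive semidefinite (psd) matrices. Define $\lp(K)$ in the same way with the cone $\R_{\ge0}^r$. We have $\sdp(K)\le\lp(K)$, and neither quantity grows under affine sections or images.

\begin{proposition}[\cite{Yann,FMPTW,GPT}]\label{prop:fact}
Let $z_x$ be finitely many points of $K$, and let $\ell_y$ be finitely many affine functions that are nonnegative on $K$. Then $\ell_y(z_x)=\Tr(A_xB_y)$ for some psd matrices $A_x,B_y$ of order $\sdp(K)+1$. The same holds with diagonal psd matrices of order $\lp(K)+1$.
\end{proposition}

If $(\ell_y(z_x))$ is the $m\times m$ identity matrix, then $\sdp(K)+1\ge m$. Indeed, the ranges of the $A_x$ and $B_y$ then contain a biorthogonal system of $m$ pairs of vectors.

\paragraph{Valued structures}
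A valued structure $\A$ has a finite universe $A$ and a weight $f^\A(\mathbf x)\in\mathbb Q_{\ge0}\cup\{\infty\}$ for each \emph{tuple} $(f,\mathbf x)$, where $f$ is a function symbol and $\mathbf x\in A^{\mathrm{ar}(f)}$. Throughout, left-hand side structures have finite weights, not all zero. Targets may have infinite costs, so hard constraints are allowed.

For $h:A\to B$, the vector $h(\A)$ has entry $\sum_{\mathbf x:h(\mathbf x)=\mathbf y}f^\A(\mathbf x)$ at $(f,\mathbf y)$. The cost of $h$ is the inner product of $h(\A)$ with the target, where $0\cdot\infty=0$. Two structures are \emph{equivalent} if they have the same optimum for every target. We use the following facts about cores.

\begin{proposition}[{\cite[Section~3 and Appendix~A]{CRZ}}]\label{prop:core}
Every $\A$ is equivalent to a core, which is unique up to isomorphism and has the form $g(\A)$ for some $g:A\to A$. If $\A$ is a core and $\omega$ is a distribution on mappings $A\to A$ with $\sum_g\omega(g)g(\A)\le\A$, then every $g$ in the support of $\omega$ is an automorphism of $\A$.
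\end{proposition}

The hypergraph $H(\A)$ has as edges the sets of entries of the tuples of positive weight. If $\A$ is a core, there are no isolated vertices, because an isolated element could be mapped to another one. The treewidth of $\A$ is that of $H(\A)$.

\paragraph{Formulations}
A \emph{support} $\bB$ is a set of tuples over a finite universe $B$. It records which tuples of the target have finite cost, and it is \emph{complete} if it contains all tuples. A mapping $h:A\to B$ is \emph{feasible} if it sends each tuple of positive weight into $\bB$. Put
\[
Q(\A,\bB)=\mathrm{conv}\{h(\A): h\text{ feasible}\}+\R_{\ge0}^{\bB}.
\]

\begin{definition}
A \emph{formulation} of $(\A,\bB)$ is a convex set $K\subseteq\R^{\bB}$ with $K+\R_{\ge0}^{\bB}=Q(\A,\bB)$.
\end{definition}

For compact convex $K$, this says exactly that minimising over $K$ gives the correct optimum for every target with support $\bB$. Equivalent structures have the same polyhedron $Q$, and hence the same formulations.

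\section{Power of sum-of-squares}\label{sec:sos}

In this section $\cB$ is a non-empty bramble of $H$ that no edge covers, and $\cS$ is the family of sets that do not cover $\cB$. Thus $\cS$ is down-closed and $E\subseteq\cS$.

\begin{theorem}[\textbf{Power of sum-of-squares}]\label{thm:sos}
For every $\eta>0$ there are a system on $H$ with no solution and a linear functional $\pE$ on the functions of its assignments such that
\[
\pE[1]=1,\qquad \pE[\viol]\le\eta,\qquad \pE[g^2]\ge0\ \text{ for every $\cS$-sum $g$}.
\]
\end{theorem}

Suppose that $H$ has treewidth $t$ and edges of size at most $t$. By Theorem~\ref{thm:st}, we may take $\cS$ to contain all sets of size $t$. This is best possible, because nonnegativity on squares of $(t+1)$-juntas implies the junction tree constraints.

The proof has two steps. In Section~\ref{sec:switch} we write a satisfying local family as an alternating sum of global distributions, in a way that no \emph{pair} of sets from $\cS$ can detect. In Section~\ref{sec:decor} we make any two juntas almost independent given their common variables. A product of two juntas then behaves as a function of their two marginals. Both steps use the following operation.

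\subsection{Attaching systems}

\begin{definition}\label{def:attach}
Let $I$ and $J$ be systems on $H$. The system $I\ltimes J$ has one copy of $J$ for each solution of $I$. A value of $v$ is a pair $(i_v,\phi_v)$, where $i_v$ is a value of $v$ in $I$, and $\phi_v$ gives a value $\phi_v(a)$ of $v$ in $J$ for every solution $a$ of $I$ with $a_v=i_v$. The relation on $e$ requires that $i_e$ satisfies $e$ in $I$, and that $(\phi_v(a))_{v\in e}$ satisfies $e$ in $J$ for every solution $a$ with $a_e=i_e$.
\end{definition}

If $J$ has no solution, then neither has $I\ltimes J$: in a solution, the copy $a=i$ would solve $J$.

Let $\kappa$ and $\tau$ be distributions on the assignments of $I$ and $J$. To sample from $\kappa\ltimes\tau$, draw $i\sim\kappa$, draw $\xi^a\sim\tau$ independently for every solution $a$, and put $\phi_v(a)=\xi^a_v$. The marginal on $S$ can be described as follows.
\begin{quote}
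$(\star)$ Draw $i_S\sim\kappa_S$. Independently for each solution $a$, draw the values of copy $a$ from $\tau_U$, where $U=\{v\in S:i_v=a_v\}$.
\end{quote}
Rule $(\star)$ also makes sense when $\kappa$ and $\tau$ are only local families on $\cS$. It then defines a local family $\kappa\ltimes\tau$, which is satisfying if $\kappa$ and $\tau$ are.

\subsection{Hidden switches}\label{sec:switch}

\begin{lemma}\label{lem:switch}
There are a system $J$ with no solution, a finite non-empty set $M$, and local families $\nu^B$ on $\cS$ for $B\subseteq M$, such that:
\begin{enumerate}
\item $\nu^\emptyset$ is satisfying;
\item $\nu^B$ is global for every $B\ne\emptyset$;
\item for all $S,T\in\cS$ there is $m\in M$ such that $\nu^{B}_S=\nu^{B\triangle\{m\}}_S$ and $\nu^{B}_T=\nu^{B\triangle\{m\}}_T$ for every $B\subseteq M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We attach a parity system to a system of switches.

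\emph{The parity system.} Fix an edge $e_0$ that meets a member of $\cB$. A value of $v$ is a vector $(z_{v,e})_{e\ni v}$ over $\mathbb F_2$ with sum $0$. Put $s_e(z)=\sum_{v\in e}z_{v,e}$. The system $\mathrm{Par}$ requires $s(z)=\mathbf 1_{e_0}$. It has no solution, since $\sum_e s_e(z)=0$ always.

Suppose that edges $e,e'$ meet a connected set $X$. Choose a path $v_1,\dots,v_p$ in $X$ and edges $e=f_0,f_1,\dots,f_p=e'$ with $v_j\in f_{j-1}\cap f_j$. Flipping $z_{v_j,f_{j-1}}$ and $z_{v_j,f_j}$ for every $j$ is a bijection on assignments. It changes only values in $X$, and it adds $\mathbf 1_e+\mathbf 1_{e'}$ to $s$.

Hence, for every edge $e$ meeting a member of $\cB$, the set $\{z:s(z)=\mathbf 1_{e_0}+\mathbf 1_e\}$ is non-empty. Let $\tau^e$ be the uniform distribution on it. For $U\in\cS$, let $\tau_U$ be the marginal on $U$ of $\tau^e$, where $e$ is any edge that meets a member of $\cB$ disjoint from $U$. The union of two such members is connected and avoids $U$, so $\tau_U$ does not depend on $e$. It follows that $\tau$ is a local family. It is satisfying, because for $U=f\in E$ we necessarily have $e\ne f$.

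\emph{The switches.} Let $M=\cB\times\cB$. For $m=(C,C')$, fix an edge $e_m$ that meets both $C$ and $C'$. In the system $\mathrm{Sw}$, for each such $m$, every vertex of $C$ holds a \emph{left} bit and every vertex of $C'$ holds a \emph{right} bit. For each $m$, every edge requires its left bits to be equal and its right bits to be equal, and $e_m$ also requires its left and right bits to agree. As $C$ and $C'$ are connected, all bits belonging to $m$ are equal in any solution.

For $B\subseteq M$ define $\kappa^B$ as follows. Independently for each $m$, draw a uniform bit $b_m$. Set the left bits of $m$ to $b_m$, and its right bits to $b_m+\mathbf 1[m\in B]$. Then $\kappa^\emptyset$ is supported on solutions, and for $m=(C,C')$ we have:
\begin{enumerate}
\item[(a)] If $S$ misses $C$ or $C'$, then $\kappa^B_S=\kappa^{B\triangle\{m\}}_S$.
\item[(b)] If $m\in B$, $i$ is in the support of $\kappa^B$, and $a$ is a solution, then $\{v:i_v=a_v\}$ misses $C$ or $C'$.
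\end{enumerate}
For (a), the set $S$ sees only one side of $m$, and that side is a uniform bit. For (b), the two sides of $m$ differ in $i$ and agree in $a$.

\emph{The combination.} Let $J=\mathrm{Sw}\ltimes\mathrm{Par}$, and let $\nu^B$ be the local family $\kappa^B\ltimes\tau$. Then $J$ has no solution and (1) holds.

For (2), pick $m=(C,C')\in B$ and consider the distribution $\kappa^B\ltimes\tau^{e_m}$. By (b), every set $U$ arising in $(\star)$ misses $C$ or $C'$, and $e_m$ meets both. So the marginal of $\tau^{e_m}$ on $U$ is $\tau_U$, and the marginals of $\kappa^B\ltimes\tau^{e_m}$ on $\cS$ form $\nu^B$.

For (3), choose $C\in\cB$ disjoint from $S$ and $C'\in\cB$ disjoint from $T$, and apply (a) to $m=(C,C')$.
\end{proof}

\subsection{Decorrelation}\label{sec:decor}

Let $I_D$ be the system with all domains $[D]$ and all relations full. Let $u$ be the uniform distribution on its assignments, and put $\varepsilon=\sqrt{k/D}$.

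\begin{lemma}\label{lem:decor}
Let $\nu$ be any distribution on the assignments of a system $J$. Let $g$ be an $S$-junta and $g'$ a $T$-junta on $I_D\ltimes J$. Under $u\ltimes\nu$, with $\|\cdot\|$ the $L^2$ norm,
\[
\Bigl|\E[gg']-\E\bigl[\E(g\mid x_{S\cap T})\,\E(g'\mid x_{S\cap T})\bigr]\Bigr|\le\varepsilon\|g\|\|g'\|.
\]
\end{lemma}

\begin{proof}
Write $x_v=(i_v,\phi_v)$, and let $\xi^a$, for $a\in[D]^V$, be the independent samples from $\nu$. Condition on $\mathcal G=(x_{S\cap T},i_S)$. This fixes some coordinates of each $\xi^a$ separately. So the $\xi^a$ remain independent, and $i_{T\setminus S}$ remains uniform and independent of them. Take the orthogonal Efron-Stein decomposition $g=\sum_{X\subseteq[D]^V}g^X$ with respect to the $\xi^a$. Here $g^\emptyset=\E(g\mid\mathcal G)$.

Let $Y$ be the set of those $a$ with $a_w=i_w$ for some $w\in T\setminus S$. Given $\mathcal G$ and $i_{T\setminus S}$, the function $g'$ depends only on $(\xi^a)_{a\in Y}$. It is therefore orthogonal to $g^X$ unless $X\subseteq Y$. A fixed non-empty $X$ lies in $Y$ with probability at most $k/D$. By Cauchy-Schwarz,
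\[
\bigl|\E[(g-g^\emptyset)g']\bigr|\le\|g'\|\Bigl(\E\sum_{\emptyset\ne X\subseteq Y}\E\bigl((g^X)^2\mid\mathcal G\bigr)\Bigr)^{1/2}\le\varepsilon\|g\|\|g'\|.
\]
Finally, $g^\emptyset$ is a function of $x_{S\cap T}$ and $i_{S\setminus T}$, and $i_{S\setminus T}$ is independent of $x_T$. Hence $\E(g^\emptyset\mid x_T)=\E(g\mid x_{S\cap T})$, and $\E[g^\emptyset g']$ is the second term in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sos}]
Take $J$, $M$ and $\nu^B$ from Lemma~\ref{lem:switch}. Our system is $I_D\ltimes J$ for a large $D$, and it has no solution. Constants hidden in $O(\cdot)$ depend only on $H$, and not on $D$.

Let $\rho^B=u\ltimes\nu^B$. By $(\star)$, the distribution $\rho^B_S$ depends only on $\nu^B_S$. So properties (1)--(3) of Lemma~\ref{lem:switch} also hold for the families $\rho^B$. For $B\ne\emptyset$, fix a global distribution realising $\nu^B$, and regard $\rho^B$ as the corresponding global distribution. Define
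\[
\lambda(g)=\sum_{\emptyset\ne B\subseteq M}(-1)^{|B|+1}\,\E_{\rho^B}[g].
\]
By property (3), any quantity $\Phi(B)$ that depends only on $\rho^B_S$ and $\rho^B_T$, for fixed $S,T\in\cS$, satisfies
\begin{equation}\label{eq:cube}
\Phi(\emptyset)=\sum_{\emptyset\neq B\subseteq M}(-1)^{|B|+1}\Phi(B).
\end{equation}
In particular, $\lambda$ agrees with $\rho^\emptyset_S$ on $S$-juntas for $S\in\cS$. Thus $\lambda(1)=1$ and $\lambda(\viol)=0$.

Let $\sigma$ be the following distribution. Choose $B\subseteq M$ and $S\in\cS$ uniformly, draw $x_S\sim\rho^B_S$, and complete it by the fixed assignment $o$. We will prove that every $\cS$-sum $g$ satisfies
\begin{equation}\label{eq:goal}
\lambda(g^2)\ge-O(\varepsilon)\,\E_\sigma[g^2].
\end{equation}
Then $\pE=(1-\eta')\lambda+\eta'\E_\sigma$, with $\eta'=\min(1,\eta/|E|)$, has all the required properties once $D$ is large.

Normalise $\E_\sigma[g^2]\le1$, and write $g=\sum_{S\in\cS}g_S$ as in~\eqref{eq:anchor}. By the choice of $\sigma$, each term of~\eqref{eq:anchor} has norm $O(1)$ under $\rho^B_S$. So $g_S$ has norm $O(1)$ under $\rho^B_S$ for every $B\subseteq M$. (If $\E_\sigma[g^2]=0$, all these norms vanish and $\lambda(g^2)=0$.) Put
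\[
\Phi_{S,T}(B)=\E_{\rho^B_{S\cap T}}\Bigl[\E_{\rho^B_S}(g_S\mid x_{S\cap T})\;\E_{\rho^B_T}(g_T\mid x_{S\cap T})\Bigr].
\]
Lemma~\ref{lem:decor} gives $\E_{\rho^B}[g_Sg_T]=\Phi_{S,T}(B)+O(\varepsilon)$ for $B\neq\emptyset$. By~\eqref{eq:cube},
\begin{equation}\label{eq:glue}
\lambda(g^2)=\sum_{S,T\in\cS}\Phi_{S,T}(\emptyset)+O(\varepsilon).
\end{equation}

From now on, all expectations and inner products refer to the local family $\rho^\emptyset$. For $U\subseteq S$ define
\[
g_{S,U}=\sum_{X\subseteq U}(-1)^{|U\setminus X|}\,\E(g_S\mid x_X).
\]
Fix $S,T\in\cS$, and let $\varphi(X)=\langle\E(g_S\mid x_X),\E(g_T\mid x_X)\rangle$ for $X\subseteq S\cap T$. Lemma~\ref{lem:decor} applies within $S\cap T$, since $\nu^\emptyset_{S\cap T}$ extends to some distribution on full assignments. It gives
\[
\langle\E(g_S\mid x_X),\E(g_T\mid x_{X'})\rangle=\varphi(X\cap X')+O(\varepsilon)\qquad(X,X'\subseteq S\cap T).
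\]
For $Z\subseteq U$, the sum of $(-1)^{|X|+|X'|}$ over all $X,X'\subseteq U$ with $X\cap X'=Z$ is $(-1)^{|U\setminus Z|}$. Therefore, for $U\subseteq S\cap T$,
\[
\langle g_{S,U},g_{T,U}\rangle=\sum_{Z\subseteq U}(-1)^{|U\setminus Z|}\varphi(Z)+O(\varepsilon).
\]
Summing over $U\subseteq S\cap T$ gives $\varphi(S\cap T)+O(\varepsilon)$, and $\varphi(S\cap T)=\Phi_{S,T}(\emptyset)$. Substituting in~\eqref{eq:glue},
\[
\lambda(g^2)=\sum_{U\in\cS}\Bigl\|\sum_{S\in\cS,\ S\supseteq U}g_{S,U}\Bigr\|^2_{\rho^\emptyset_U}+O(\varepsilon).
\]
This proves~\eqref{eq:goal}.
\end{proof}

\section{Size of semidefinite formulations}

We can now state the main result.

\begin{theorem}[\textbf{Exact exponent}]\label{thm:main}
Let $\A$ be a finite-valued structure whose core has treewidth $t$.
\begin{enumerate}
\item For every support $\bB$ on $n$ elements, $(\A,\bB)$ has a formulation $K$ with $\lp(K)\le|A|\,n^{t+1}$.
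\item For the complete support $\bB$ on $n$ elements, every formulation $K$ of $(\A,\bB)$ has $\sdp(K)=\Omega((n/\log n)^{t+1})$. The implied constant depends only on $\A$.
\end{enumerate}
\end{theorem}

We deduce it from a statement about marginal polytopes. For $\alpha\ge1$, an \emph{$\alpha$-relaxation} of $P=P(H,\mathbf n)$ is a convex set $K\supseteq P$ such that $\inf_K\langle w,\cdot\rangle\ge\frac1\alpha\min_P\langle w,\cdot\rangle$ for every $0/1$ cost vector $w$. Let $W(H,\mathbf n)$ be the size of the largest table in a best tree decomposition:
\[
W(H,\mathbf n)=\min_{\text{tree decompositions}}\ \max_{\text{bags }S}\ \prod_{v\in S}n_v.
\]
The junction tree program shows that $\lp(P)\le kW(H,\mathbf n)$.

\begin{theorem}[\textbf{Optimality of junction trees}]\label{thm:junction}
For every hypergraph $H$ and $\alpha\ge1$ there is $c>0$ such that, for all $\mathbf n$, every $\alpha$-relaxation $K$ of $P(H,\mathbf n)$ satisfies
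\[
\sdp(K)\ge c\,W/(\log 2W)^k,\qquad\text{where } W=W(H,\mathbf n).
\]
If all $n_v$ equal $n\ge2$ and $H$ has treewidth $t$, then $\sdp(K)\ge c\,(n/\log n)^{t+1}$.
\end{theorem}

\begin{example}
Consider finding a minimum-weight $k$-clique with one vertex in each of $k$ parts of size $n$. It needs semidefinite programs of size $\Omega((n/\log n)^k)$, although the input has only $O(n^2)$ numbers. The same holds for approximating the minimum within any constant factor. For a cycle of any fixed length the exponent is $3$.
\end{example}

\subsection{Lifting}\label{sec:lift}

Let $\cS$ be a down-closed family, let $F:\prod_v\Gamma_v\to\R_{\ge0}$, and let $\pE$ be a linear functional with $\pE[F]<0$. We regard these data as fixed. Let $\mu$ be a distribution on another finite product $\prod_vD_v$.

A \emph{position} is a pair $(v,i)$ with $i\in D_v$. A \emph{table} $y$ gives a value $y(v,i)\in\Gamma_v$ to each position, and we put $y_x=(y(v,x_v))_{v\in V}$. Tables are always drawn uniformly, so $y_x$ is uniform for each fixed $x$. For a set $J$ of positions let $J(x)=\{v:(v,x_v)\in J\}$, and define
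\[
p(s)=\max_{|J|\le s}\ \Pr_{x\sim\mu}[J(x)\notin\cS].
\]

In the proofs we scale $F$ to have mean $1$ under the uniform distribution. We write $\pE[g]=\E[\Delta g]$ for a function $\Delta$, and set $L=\max|\Delta|$, $\Lambda=\max F$ and $\gamma=-\pE[F]$. Note that $0<\gamma\le L$.

\begin{lemma}\label{lem:sdplift}
Suppose that $\pE[g^2]\ge0$ for every $\cS$-sum $g$. There are $c,C>0$, independent of $\mu$ and the $D_v$, with the following property. If $F(y_x)=\Tr(A_xB_y)$ for all $y$ and all $x$ in the support of $\mu$, with psd matrices of order $r$, then $r\cdot p(C\log2r)\ge c$.
\end{lemma}

\begin{proof}
Restrict to the range of $\E_xA_x$ and change basis, so that $\E_xA_x=I$. This does not increase $r$. Now $\Tr B_y=\E_xF(y_x)\le\Lambda$ and $\E_y\Tr B_y=1$. The event $\Tr A_x\le2r$ has probability at least $1/2$, and from now on we condition $x$ on it. Then
\[
A_x\preceq2rI,\qquad\E_xA_x\preceq2I,\qquad\Pr_x[J(x)\notin\cS]\le2p(|J|).
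\]

We first replace $B_y$ by the square of a matrix of low degree. Let $T(y)=\E_x[\Delta(y_x)A_x]$ and $U(y)=I-T(y)/2L$. We have $0\preceq U\preceq2I$, and
\[
\E_y\Tr(UB_y)=1+\delta,\qquad\text{where }\delta=\gamma/2L.
\]
With $\|U\|$ denoting the largest eigenvalue, it follows that
\[
1+\delta\le\E_y[\|U\|\Tr B_y]\le1+\delta/2+2\Lambda\Pr_y[\|U\|>1+\delta/2].
\]
So the last probability is at least $\delta/4\Lambda$. The moments $m_j=\E_y\Tr U^j$ form a log-convex sequence with $m_0=r$. Hence
\[
\frac{m_{2\ell+1}}{m_{2\ell}}\ge\Bigl(\frac{m_{2\ell}}{m_0}\Bigr)^{1/2\ell}\ge\Bigl(\frac{\delta}{4\Lambda r}\Bigr)^{1/2\ell}(1+\delta/2)\ge1+\delta/4
\]
for some integer $\ell=O(\log2r)$. The symmetric matrix $G=U^\ell/\sqrt{m_{2\ell}}$ satisfies $\E_y\Tr G^2=1$ and $\E_y\Tr(TG^2)\le-\gamma/4$. With $u_x(y)=A_x^{1/2}G(y)$ and the Frobenius norm, this gives
\begin{equation}\label{eq:neg}
\E_{x,y}\bigl[\Delta(y_x)\|u_x\|^2\bigr]\le-\gamma/4,\qquad\E_{x,y}\|u_x\|^2\le2.
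\end{equation}

The matrix $T$ is a sum of terms that each depend on $k$ positions of $y$. So $G$ has an Efron-Stein decomposition $G=\sum_JG_J$ over sets $J$ of at most $k\ell$ positions, and $\sum_J\E\|G_J\|^2=1$. Let
\[
w_x=A_x^{1/2}\sum_{J:\,J(x)\notin\cS}G_J .
\]
By orthogonality, $\E_{x,y}\|w_x\|^2\le\beta$, where $\beta=4r\,p(k\ell)$.

Fix $x$, and fix $y$ outside the positions $(v,x_v)$. Every entry of $u_x-w_x$ is then an $\cS$-sum in $y_x$. Hence $\E[\Delta(y_x)\|u_x-w_x\|^2]\ge0$. Since
\[
\|u_x\|^2=\|u_x-w_x\|^2+2\langle u_x,w_x\rangle-\|w_x\|^2,
\]
Cauchy-Schwarz and~\eqref{eq:neg} yield $\gamma/4\le L(2\sqrt{2\beta}+\beta)$. Thus $\beta$ is at least a positive constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:junction}]
We first find a bramble $\cB$ such that every cover $S$ has $\prod_{v\in S}n_v\ge W/2^k$. Let $G'$ be the Gaifman graph with each vertex $v$ replaced by a clique $K_v$ of size $\lfloor\log n_v\rfloor+1$, where the cliques of adjacent vertices are completely joined. In a tree decomposition of $G'$, replace each bag by the set of those $v$ whose whole clique it contains. By the Helly property of subtrees, the result is a tree decomposition of $H$. So every tree decomposition of $G'$ has a bag of size at least $\log W$.

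By Theorem~\ref{thm:st}, $G'$ has a bramble whose covers all have size at least $\log W$. Let $\cB$ be its projection to $V$. If $S$ covers $\cB$, then $\bigcup_{v\in S}K_v$ covers the original bramble, and the required bound follows. When all $n_v$ are equal, we instead take $\cB$ directly from Theorem~\ref{thm:st}. As $H$ has finitely many brambles, constants may depend on $\cB$.

Suppose that some edge $e$ covers $\cB$. The coordinates $(e,b)$ are nonnegative on $K$, and on suitable vertices of $P(H,\mathbf n)$ they form an identity matrix. So $\sdp(K)+1\ge\prod_{v\in e}n_v$, and we are done.

Otherwise, apply Theorem~\ref{thm:sos} with $\eta=1/2\alpha$, and let $F=\viol-1/\alpha$. Then $F\ge0$ and $\pE[F]<0$. Take $D_v=[n_v]$ and $\mu$ uniform. For a table $y$, let $w^y$ be the $0/1$ vector that equals $1$ at $(e,b)$ when $(y(v,b_v))_{v\in e}\notin R_e$. An assignment $x$ has cost $\viol(y_x)\ge1$. Therefore $\langle w^y,\cdot\rangle-1/\alpha$ is nonnegative on $K$, and its value at $x$ is $F(y_x)$. By Proposition~\ref{prop:fact} and Lemma~\ref{lem:sdplift}, $r=\sdp(K)+1$ satisfies $r\cdot p(C\log2r)\ge c$.

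For $s\ge1$, a union bound over the covers $S$ of $\cB$ gives
\[
p(s)\le\sum_S\prod_{v\in S}\frac{s}{n_v}\le\frac{4^ks^k}{W}.
\]
In the uniform case every cover has at least $t+1$ elements, so $p(s)\le2^k(s/n)^{t+1}$. Both bounds of the theorem follow.
\end{proof}

\subsection{From hypergraphs to valued structures}

A formulation for a valued structure may exploit the repetition of symbols. The next lemma shows that for a core this does not help.

Let $\A$ be a core, $\bB$ a support, and $\pi:B\to A$ a surjection. Let $I(\bB,\pi)$ be the following system on $H(\A)$. The domain of $v$ is $\pi^{-1}(v)$. An assignment $b$ to $e$ lies in $R_e$ if $(f,b(\mathbf x))\in\bB$ for every tuple $(f,\mathbf x)$ of positive weight whose set of entries is $e$. The solutions are the feasible mappings $h$ with $\pi\circ h=\mathrm{id}$. Every system on $H(\A)$ arises in this way from a support with $O(\max_e|R_e|)$ tuples, where the constant depends on $\A$: take the disjoint union of the domains, and the tuples $(f,b(\mathbf x))$ with $b\in R_e$.

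\begin{lemma}\label{lem:section}
For every formulation $K$ of $(\A,\bB)$, the polytope $P(I(\bB,\pi))$ is an affine image of an affine section of $K$.
\end{lemma}

\begin{proof}
Let $\pi_*$ be the linear map that adds up the coordinates of tuples with the same image under $\pi$. Let $P'$ be the convex hull of the vectors $h(\A)$ over the solutions $h$. Then $P(I(\bB,\pi))$ is a linear image of $P'$. We show that $P'=\{z\in K:\pi_*z=\A\}$.

Let $z\in K$ with $\pi_*z\le\A$. We have $z\ge\sum_h\omega(h)h(\A)$ for some distribution $\omega$ on feasible mappings. Applying $\pi_*$ and Proposition~\ref{prop:core}, we see that $g=\pi\circ h$ is an automorphism for every $h$ in the support. Thus $\pi_*\sum_h\omega(h)h(\A)=\A$, which forces $z=\sum_h\omega(h)h(\A)$. Moreover, $h\circ g^{-1}$ is a solution with the same vector as $h$. Hence $z\in P'$ and $\pi_*z=\A$.

Conversely, let $h$ be a solution. Some $z\in K$ satisfies $z\le h(\A)$, and then $\pi_*z\le\A$. By the above, $\pi_*z=\A=\pi_*h(\A)$, so $z=h(\A)$. As $K$ is convex, $P'\subseteq K$.
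\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may replace $\A$ by its core. The feasible mappings are the solutions of a system on $H(\A)$ with domains $B$, and a linear image of its marginal polytope is a formulation. The junction tree program then gives (1).

For (2), choose $\pi$ with all fibres of size at least $\lfloor n/|A|\rfloor$. All relations of $I(\bB,\pi)$ are full, so Lemma~\ref{lem:section} and Theorem~\ref{thm:junction} apply.
\end{proof}

\section{Sparse targets and unbounded arity}

When the arity is large, a target is given by listing its finite-cost tuples. We therefore measure a support by its number $N$ of tuples.

For $h:2^V\to\R$, let $\width(h)$ be the minimum, over tree decompositions of $H$, of the largest value of $h$ on a bag. Each of the following parameters is the supremum of $\width(h)$ over a family of functions satisfying $h(e)\le1$ for all $e\in E$.
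\begin{itemize}
\item The \emph{adaptive width} $\adw(H)$ uses the nonnegative modular functions with $h(\emptyset)=0$.
\item The \emph{entropic width} $\entw(H)$ uses the positive multiples of entropy functions of finite random variables indexed by $V$.
\item The \emph{submodular width} $\subw(H)$ uses the monotone submodular functions with $h(\emptyset)=0$.
\end{itemize}
We have $\adw\le\entw\le\subw$. Marx~\cite[Section~7]{Marx13} proved that a class of hypergraphs has bounded adaptive width if and only if it has bounded submodular width. This is a purely combinatorial statement.

Let $\lp_\A(N)$ be the least $r$ such that, for every support $\bB$ with at most $N$ tuples, $(\A,\bB)$ has a formulation $K$ with $\lp(K)\le r$. Define $\sdp_\A(N)$ likewise.

\begin{theorem}[\textbf{Sparse targets}]\label{thm:sparse}
Let $H$ be the hypergraph of the core of $\A$. As $N\to\infty$,
\[
\lp_\A(N)=N^{\entw(H)\pm o(1)}\qquad\text{and}\qquad\sdp_\A(N)\ge N^{\adw(H)-o(1)}.
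\]
\end{theorem}

\begin{theorem}[\textbf{Classification}]\label{thm:class}
For a class $\cC$ of finite-valued structures, the following are equivalent:
\begin{enumerate}
\item There are a function $f$ and a constant $c$ with $\lp_\A(N)\le f(\A)N^c$ for all $\A\in\cC$ and $N\ge1$.
\item The same holds for $\sdp_\A(N)$.
\item The cores of the structures in $\cC$ have bounded submodular width.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (1) $\Rightarrow$ (2) is immediate. By Theorem~\ref{thm:sparse}, (2) bounds the adaptive width of the cores, which gives (3) by Marx's result. Finally, (3) bounds the entropic width, which gives (1).
\end{proof}

It remains to prove Theorem~\ref{thm:sparse}. We assume that $\A$ is a core.

\subsection{Upper bound}

We use the uniformisation method of~\cite{Marx13,ANS,FKZ}. Let $\Omega$ be the set of feasible mappings. It has at most $N$ restrictions to each edge, so $|\Omega|\le N^k$. Put $L=(k\log N+1)^{2^k}$.

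Let $\mu$ be uniform on a non-empty set $\Omega'\subseteq\Omega$. Classify each $x\in\Omega'$ by the integers $a_S=\lfloor-\log\mu_S(x_S)\rfloor$ for $S\subseteq V$. Some class $\Omega''$ contains at least a $1/L$ fraction of $\Omega'$. It has at most $2^{a_S+1}$ restrictions to $S$. Under the uniform distribution on $\Omega''$, each of them has probability at most $L2^{-a_S}$. If $h$ is the entropy function of that distribution, then $\Omega''$ has at most $2L\cdot2^{h(S)}$ restrictions to $S$.

Since $h(e)\le\log N$ for all edges, some tree decomposition has $h(S)\le\entw(H)\log N$ on every bag. Take the restrictions of $\Omega''$ as its tables. The resulting junction tree program has size at most $2kLN^{\entw(H)}$. It describes the convex hull of a set between $\Omega''$ and $\Omega$.

Start with $\Omega'=\Omega$, remove $\Omega''$, and repeat. After $O(kL\log N)$ rounds nothing remains. To describe the convex hull of the union, take all these programs together and require only that their total masses add up to $1$. The size is $N^{\entw(H)+o(1)}$.

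\subsection{Lower bounds}

For the semidefinite bound, take a modular function $h$ as in the definition of adaptive width, and let $n_v=\lceil N^{h(\{v\})}\rceil$. The full relations have $O(N)$ tuples, and $W(H,\mathbf n)\ge N^{\width(h)}$. Theorem~\ref{thm:junction} and Lemma~\ref{lem:section} give the bound.

For the linear bound we must handle arbitrary down-closed families, which need not come from a bramble. The next lemma is a probabilistic counterpart of the fact that local consistency fails in the absence of a tree projection~\cite{GS}. It iterates an obstruction from~\cite{Vor,AK}.

\begin{lemma}\label{lem:base}
Let $\cS\supseteq E$ be down-closed, and suppose that no tree decomposition of $H$ has all its bags in $\cS$. Then some system on $H$ has no solution but has a satisfying local family on $\cS$.
\end{lemma}

\begin{proof}
First let $\mathcal T$ be down-closed with $E\subseteq\mathcal T\subseteq\cS$. We construct a local family on $\mathcal T$ such that no assignment lies in all of its supports.

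The hypergraph $\mathcal T$ has no join tree, so it is not both conformal and chordal~\cite{BFMY}. Hence there is a set $U$ such that the maximal members of $\mathcal T$ inside $U$ are either the edges of a cycle, or all sets $U\setminus\{v\}$ with $|U|\ge3$. In both cases every vertex of $U$ lies in the same number $d\ge2$ of these sets.

Give the vertices of $U$ the domain $\mathbb Z_d$, and the other vertices a single value. On each maximal set take the uniform distribution subject to a prescribed sum. This sum is $1$ for one of the sets and $0$ for the others. Proper subsets get uniform marginals, so this defines a local family on $\mathcal T$. Adding up the equations gives $0=1$, as required.

Now let $\nu$ be any local family on $\cS$. For an assignment $x$, put $\cS_x=\{S\in\cS:\nu_S(x_S)>0\}$, and call $x$ \emph{alive} if $E\subseteq\cS_x$. Let $\tau^x$ be the family constructed above for $\mathcal T=\cS_x$. Attach one copy of its domains to each alive $x$, as in Definition~\ref{def:attach}. Define a new local family by $(\star)$, using $\tau^x$ for copy $x$. This is possible because the set $U$ in $(\star)$ satisfies $x_U=i_U$, and so belongs to $\cS_x$.

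Let $x'$ be a new alive assignment with first components $x$. Then $\cS_{x'}\subseteq\cS_x$, so $x$ is alive. Moreover, the values of copy $x$ fall outside the support of some $\tau^x_S$, and that $S$ is not in $\cS_{x'}$. So $\cS_{x'}\subsetneq\cS_x$.

Start from one-element domains and repeat this step. After at most $|\cS|$ rounds no assignment is alive. Let $R_e$ be the support of $\nu_e$.
\end{proof}

We return to the notation of Section~\ref{sec:lift}.

\begin{lemma}\label{lem:lplift}
Suppose that $\pE[g]\ge0$ for every nonnegative $S$-junta $g$ with $S\in\cS$. Then the conclusion of Lemma~\ref{lem:sdplift} holds for diagonal psd matrices.
\end{lemma}

\begin{proof}
Write $F(y_x)=\sum_{j\le r}a_j(x)b_j(y)$ with nonnegative factors and $\E_yb_j=1$. Then $\sum_ja_j(x)=1$ for each $x$. Let $\delta=\gamma/8L$, and call $j$ \emph{heavy} if $\E_xa_j\ge\delta/r$.

For heavy $j$ we have $b_j\le\Lambda r/\delta$. So the distribution with density $b_j$ has relative entropy at most $\ln(\Lambda r/\delta)$ from the uniform one. Starting from $J_j=\emptyset$, add at most $k$ positions to $J_j$ whenever this raises the relative entropy of the marginal on $J_j$ by more than $\delta^2/2$. The process ends with $|J_j|\le C\log2r$.

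By the chain rule and Pinsker's inequality, for every $x$ the density of $y_x$ under $b_j$ is within $L^1$ distance $\delta$ of a nonnegative $J_j(x)$-junta. Hence $\E_y[\Delta(y_x)b_j(y)]\ge-L\delta$ whenever $J_j(x)\in\cS$.

Suppose that $r\cdot p(C\log2r)<1/2$. By a union bound and Markov's inequality, there is an $x$ such that $J_j(x)\in\cS$ for all heavy $j$, while the remaining $a_j(x)$ add up to at most $2\delta$. Then
\[
-\gamma=\sum_ja_j(x)\,\E_y[\Delta(y_x)b_j(y)]\ge-3L\delta,
\]
a contradiction.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:sparse}. Fix a distribution with rational probabilities on assignments to $V$. Let $h$ be its entropy function, and assume that $s=\max_eh(e)>0$. Put $\theta=\width(h)$. By continuity, $\theta/s$ can be made arbitrarily close to $\entw(H)$.

Let $m$ be a multiple of the denominators of the probabilities. Let $\Omega$ consist of the sequences of $m$ assignments with exactly this empirical distribution. We view such a sequence as a single assignment, giving each $v$ the sequence of its $m$ values. Let $\mu$ be uniform on $\Omega$. Its marginal on $S$ is uniform on a set of size $2^{mh(S)-O(\log m)}$, which is at most $2^{mh(S)}$. Let $I$ be the system whose relations are the restrictions of $\Omega$ to the edges. We claim that
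\begin{equation}\label{eq:lplow}
\lp(P(I))\ge2^{m\theta-O(\log m)}.
\end{equation}

Let $\cS=\{S:h(S)<\theta\}$. If some edge $e$ is not in $\cS$, the identity matrix on the coordinates $(e,b)$ gives~\eqref{eq:lplow}. Otherwise Lemma~\ref{lem:base} applies, and it provides a system and a local family $\nu$ that do not depend on $m$.

With $g_S$ as in~\eqref{eq:anchor}, define $\pE[g]=\sum_{S\in\cS}\E_{\nu_S}[g_S]$. This functional agrees with $\nu_T$ on $T$-juntas for each $T\in\cS$. So $F=\viol-1$ is nonnegative and has $\pE[F]=-1$. As in the proof of Theorem~\ref{thm:junction}, $F(y_x)$ is the value at $x$ of an affine function that is nonnegative on $P(I)$. For $q\ge1$ we have
\[
p(q)\le2^kq^k\,2^{-m\theta+O(\log m)}.
\]
Proposition~\ref{prop:fact} and Lemma~\ref{lem:lplift} now give~\eqref{eq:lplow}.

The system $I$ comes from a support with $O(2^{ms})$ tuples. Lemma~\ref{lem:section} and the monotonicity of $\lp_\A$ yield $\lp_\A(N)\ge N^{\theta/s-o(1)}$. This completes the proof. \qed

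\section{Related problems}

For sparse targets, we have only placed the semidefinite exponent between the adaptive and the entropic width. It would equal the entropic width if Theorem~\ref{thm:sos} held for every down-closed family that contains the edges and admits no tree decomposition. Our proof uses a bramble, and we do not know whether this is necessary.

The domains in Theorem~\ref{thm:sos} grow quickly with the hypergraph, so our bounds need $n$ to be large compared with $k$. They do not settle the question, raised in~\cite{AFHMS} for linear programs, of whether the Boolean marginal polytope of every graph of treewidth $t$ needs size $2^{\Omega(t)}$.

\end{document}
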